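\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H^{n-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title[One-sided rigidity]{One-sided rigidity for entire solutions to the sigma-2 equation and its failure in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions up to seven, every entire solution to the sigma-2 equation that lies above a paraboloid is a quadratic polynomial. From dimension eight on, there are positive nonquadratic entire solutions. In all dimensions, rigidity holds under a condition on the values of the solution that covers both semiconvexity and quadratic growth.
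\end{abstract}
\maketitle

\section{Introduction}

We determine the dimensions in which a one-sided quadratic bound, with no assumption on derivatives, forces an entire solution of
\begin{equation}\label{eq}
\sigma_2(D^2u)=\tfrac12\left[(\Delta u)^2-|D^2u|^2\right]=1
\end{equation}
to be quadratic.

\begin{theorem}\label{main}
Let $u$ be a smooth solution to \eqref{eq} on $\R^n$ such that, for some $K>0$,
\begin{equation}\label{low}
u(x)\ge -K(1+|x|^2).
\end{equation}
If $n\le7$, then $u$ is quadratic. The same is true for every $n$ if in addition
\begin{equation}\label{seg}
u(z)\le K\left(1+|x|^2+|y|^2+u^+(x)+u^+(y)\right)\quad\text{whenever } z\in[x,y].
\end{equation}
\end{theorem}

\begin{theorem}\label{ex}
For every $n\ge8$, equation \eqref{eq} has a smooth positive solution on $\R^n$ that is not quadratic and satisfies $u\le C(1+|x|)^{128}$.
\end{theorem}

Rigidity was proved for semiconvex solutions in dimension three by Yuan \cite{Y}, for almost convex solutions by Chang--Yuan \cite{ChY}, and for all semiconvex solutions by Shankar--Yuan \cite{SY1}. For solutions with $|u|\le C(1+|x|^2)$ it follows from the interior Hessian estimates of Warren--Yuan \cite{WY} for $n=3$, Shankar--Yuan \cite{SY2} for $n=4$, and Li--Wu \cite{LW} for all $n$. Semiconvexity and quadratic growth each imply \eqref{low} and \eqref{seg}, so Theorem \ref{main} contains these rigidity results in every dimension; its proof uses the estimate of \cite{LW}. Following Bao--Chen--Guan--Ji \cite{BCGJ}, Hu--Jiao \cite{HJ} obtained rigidity for all $\sigma_k$ equations when $u\ge b|x|^2-B$ with $b>0$. For $k=2$, our theorems say that $b$ may be any real number when $n\le7$, and that even $b=0$ is not allowed when $n\ge8$. Warren's saddle solution \cite{W}, which is exponentially negative along a ray, shows that some lower bound is needed for $n\ge3$. We do not determine the best exponent in \eqref{low}, and we do not treat $k\ge3$, for which see \cite{ZZ}, \cite{QYZZ}.

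The dimension enters through minimal hypersurfaces. Under \eqref{low}, the rescalings $R^{-2}u(Rx)$ may tend to $+\infty$ on an open set. The boundary of this set is a limit of stable minimal hypersurfaces, hence is flat for $n\le7$ (Proposition \ref{class}). We reduce to the case where the sublevel sets collapse onto a hyperplane. A minimum principle (Proposition \ref{min}) and a Harnack inequality along hypersurfaces (Proposition \ref{harn}) then show that a normalized partial Legendre transform of $u$ has a harmonic limit. This forces $D^2u(0)$ to be infinite (Proposition \ref{flat}), so no collapse occurs. In $\R^8$ the sublevel sets can collapse onto the Simons cone, and we construct such a solution between explicit barriers, in the manner of Bombieri--De Giorgi--Giusti \cite{BDG}.

Several ideas come from earlier work. The relation between \eqref{eq} and minimal hypersurfaces was developed by Mooney \cite{M}, and our exclusion of half spaces in Section 4 is a variant of his Theorem 1.1. Proposition \ref{min} is an asymptotic analogue of Kiselman's minimum principle \cite{K}. The use of one-sided minimization is inspired by White \cite{Wh}, and is carried out with the sub-calibrations of \cite{DP}. The inf-convolution in Section 3 is a form of the Legendre--Lewy transform of \cite{ChY}, \cite{SY1}. The limit equation in Section 4 is Donaldson's equation, whose linearization by a partial Legendre transform appears in He \cite{He}.

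\section{A minimum principle for thin sublevel sets}

For $n=2$, Theorem \ref{main} is J\"orgens' theorem, so let $n\ge3$. We write $x=(x_1,x')$, and primes refer to $\R^{n-1}$. A \emph{graph} is a set $\{x_1=\Gamma(x')\}$ with $\Gamma$ continuous. A matrix, or a function with that Hessian, is \emph{admissible} if $\sigma_1,\sigma_2>0$. Adding a nonnegative matrix preserves admissibility and does not decrease $\sigma_2$. A sequence $g_j$ \emph{epi-converges} to $g$ if $\liminf g_j(x_j)\ge g(x)$ whenever $x_j\to x$, and $g_j(x_j)\to g(x)$ for some $x_j\to x$. Every sequence has an epi-convergent subsequence. We pass to subsequences freely.

We use two interior estimates. An admissible solution of $\sigma_2=\text{const}$ satisfies $\sup_{B_{r/2}}|Du|\le C(n)r^{-1}\sup_{B_r}|u|$ \cite[Theorem 3.1]{T}. A smooth solution of \eqref{eq} satisfies $\sup_{B_{1/2}}|D^2u|\le C(n,\sup_{B_2}|u|)$ \cite[Theorem 1.1]{LW}. By Evans--Krylov, locally bounded sequences of solutions are then smoothly precompact, and
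\begin{equation}\label{LW}
u\text{ is quadratic if }R_j^{-2}u(R_jx)\text{ is bounded on }B_2\text{ for some }R_j\to\infty.
\end{equation}

\subsection{Mean convex sublevel sets}
Let $\PP$ be the convex cone of smooth functions with $\Delta f\ge f_{ee}$ for all unit vectors $e$. It contains the admissible functions, since these have $\Delta f>|D^2f|$. Also
\begin{equation}\label{Ah}
Ax_1^2-h(x')\in\PP\qquad\text{if }\Delta'h\le0\text{ and }2A\ge|D^2h|.
\end{equation}
Functions in $\PP$ are subharmonic on $\R^n$ and on every minimal hypersurface.

Continuous boundary values on $\partial B'_r$, bounded by $\delta\le r$, span a minimal graph with the same bound. Its derivatives on smaller balls are $O(\delta)$ \cite[Chapter 16]{GT}. We call this the \emph{minimal replacement}. It does not increase the maximum of a function in $\PP$. When $\delta/r$ is small, its inner half remains a graph after a small rotation.

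For $f\in\PP$ and $\e>0$ we have
\begin{equation}\label{cal}
\dv X\ge\gamma_\e(|Df|)\Delta f\ge0,\qquad X=\frac{Df}{\sqrt{\e^2+|Df|^2}},\quad \gamma_\e(t)=\frac{\e^2}{(\e^2+t^2)^{3/2}}.
\end{equation}

\begin{lemma}\label{geo}
Let $f\in\PP$.

(a) If $f(x)>s$, the component $G$ of $x$ in $\{f>s\}\cap B_r(x)$ has $|G|\ge c(n)r^n$.

(b) If $f\le s$ on two graphs over $B_r'(x')$ that lie in $\{|x_1|\le c(n)r\}$, then $f\le s$ on the vertical segment joining them over $x'$.

(c) Suppose that over $B'_{2r}$ we have $f\ge s+\kappa$ for $\delta\le|x_1|\le1$, where $\kappa>0$ and $\delta<1/2$, and that every vertical line meets $\{f\le s\}$. Call a line bad if a point of $\{f\ge s+\kappa\}$ lies on it between two points of $\{f\le s\}$. Then the bad lines over $B_r'$ have measure at most $C(n)\delta r^{n-2}$.
\end{lemma}

\begin{proof}
Put $\chi=\min\{1,(f-s)^+/\kappa\}$. Test \eqref{cal} with $\eta\chi1_G$, where $\eta$ is a cutoff, and let $\e\to0$. This gives $\int_G\eta|D\chi|\le\int_G\chi|D\eta|$. By the Sobolev inequality and $\kappa\to0$, the positive function $m(\rho)=|G\cap B_\rho(x)|$ satisfies $m^{(n-1)/n}\le Cm'$ a.e. This proves (a). In (b), a component of $\{f>s\}$ trapped between the graphs would violate (a).

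For (c), let $\chi_0=\min\{1,(|x_1|-\delta)^+/\delta\}\le\chi$, and test \eqref{cal} with $\eta(x')(\chi-\chi_0)$. We get
\[
\int\eta|D\chi|\,dx\le2\int\eta\,dx'+4\delta\int|D\eta|\,dx'.
\]
The variation of $\chi$ is at least $2$ on every line, and at least $4$ on a bad line.
\end{proof}

\begin{lemma}\label{abp}
Let $g_j$ be lower semicontinuous and locally uniformly bounded below on a domain in $\R^m$, and epi-converge to $g$. Suppose that $\limsup\Delta P_j\le0$ whenever, along a subsequence, quadratic polynomials $P_j$ with bounded coefficients touch $g_j$ from below at points of a fixed compact set. Then $g$ is superharmonic or identically $+\infty$, and $g_j\to g$ locally in measure.
\end{lemma}

\begin{proof}
The first assertion is the stability of viscosity supersolutions. Let $Y$ be a compact subset of $\{g\le s\}$. For large $A$, let $K_j$ be the set of minimum points of $g_j+\frac A2|\cdot-y|^2$, $y\in Y$, in a fixed compact neighborhood of $Y$. It lies within $C/\sqrt A$ of $Y$, and $g_j\le s+o(1)$ on it. As usual in the ABP estimate \cite[Chapter 3]{CC}, inf-convolution lets us assume that $g_j$ is semiconcave. Almost everywhere on $K_j$ we have $D^2g_j\ge-AI$, so the hypothesis gives first $D^2g_j\le mAI$ and then $\Delta g_j\le o(1)$. By the arithmetic-geometric mean inequality, the map $x\mapsto x+Dg_j/A$ from $K_j$ onto $Y$ has Jacobian at most $1+o(1)$. Hence $|K_j|\ge|Y|-o(1)$. Letting $A\to\infty$, we find $|Y\cap\{g_j>s+\kappa\}|\to0$ for every $\kappa>0$. Together with $\liminf g_j\ge g$, this is convergence in measure.
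\end{proof}

\subsection{The minimum principle}
Let $\Omega\subset\R^{n-1}$ be open. A sequence $f_j\in\PP$ is \emph{thin} over $\Omega$ if, on $\Omega\times[-1,1]$, it is locally uniformly bounded below and tends to $+\infty$ locally uniformly off $\{x_1=0\}$. It is \emph{spanned} if each point of $\Omega$ has a neighborhood over which, for large $j$, there are graphs with $f_j\le C$. We set
\[
\phi_j(x')=\min_{|x_1|\le1}f_j(x_1,x').
\]

\begin{proposition}\label{min}
Let $f_j$ be thin and spanned, and let $\phi_j\to\phi$ locally in measure. Then $\phi$ agrees a.e.\ with a subharmonic function $\psi$. Moreover, if $h$ is continuous and $h>\psi$ on a compact set $D\subset\Omega$, then for large $j$ there is a graph over $D$ on which $f_j<h$.
\end{proposition}

\begin{proof}
Steps 1 and 2 concern arbitrary thin sequences.

\textit{Step 1. Thickening.} Let $r\in\{1,2\}$. Suppose $f_j\le s$ on minimal graphs $\Gamma_j$ over $B'_{2r}$. Suppose also that over a subset of $B_r'$ of measure at least $\mu$ there are points with $f_j\le s$ and $x_1\ge\Gamma_j+\tau_j$, where $\tau_j>0$. We claim that for every $\kappa>0$ and large $j$,
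\begin{equation}\label{thick}
f_j<s+\kappa\quad\text{on }\{|x'|\le r,\ \Gamma_j\le x_1\le\Gamma_j+c\tau_j\},\qquad c=c(n,\mu)\in(0,1).
\end{equation}

Choose a common regular value $s'\in(s+\kappa/2,s+\kappa)$ of the $f_j$. Let $b_j(x')$ be the first height above $\Gamma_j$ at which $f_j=s'$. Then $g_j=(b_j-\Gamma_j)/\tau_j$ is positive and lower semicontinuous. If $P_j$ touches $g_j$ from below, the restriction of $f_j$ to the graph $\Gamma_j+\tau_jP_j$ has a local maximum at the contact point, where $Df_j$ is a positive multiple of the upward normal. Since $f_j\in\PP$, the minimal surface operator of $\Gamma_j+\tau_jP_j$ is nonpositive there. It equals $\tau_j(\Delta P_j+o(1))$, because $\tau_j\to0$ and $\Gamma_j\to0$ in $C^2_{\rm loc}$. So Lemma \ref{abp} applies to $g_j$.

By Lemma \ref{geo}(c), $g_j\ge1$ on a subset of $B_r'$ of measure $\mu-o(1)$. Every limit $g$ is thus nonnegative, superharmonic or infinite, and at least $1$ on a set of measure $\mu$. The mean value inequality gives $g\ge2c$ on $\overline{B'_r}$, and \eqref{thick} follows.

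\textit{Step 2. Lowering the level.} Suppose $f_j\le1$ on graphs over $\overline{B_4'}$, and $\phi_j<0$ on half of $B_1'$. We claim that for large $j$ there are graphs over $B_1'$ with $f_j\le1-c(n)$.

Take the graphs $\Gamma_j$ to be minimal. Over each point of that half, choose measurably a height $z_j\ne\Gamma_j$ at which $f_j<0$. Let $\tau_j$ be a median of $|z_j-\Gamma_j|$. After a reflection, Step 1 with $r=2$ gives $f_j<1+\kappa$ between $\Gamma_j$ and $\Gamma_j+c_1\tau_j$. If $|z_j-\Gamma_j|\le\tau_j$, then the distance of $z_j$ from one of these two graphs lies in $[c_1\tau_j/2,2\tau_j]$. Renaming that graph $\Gamma_j$, and reflecting again if necessary, we arrange that
\[
t:=(x_1-\Gamma_j)/\tau_j\in[c_1/2,2]
\]
at the chosen points over a set of measure at least $|B_1'|/16$.

For fixed $\delta\in(0,1/4)$ and large $j$, the function $\Phi=\exp(t+\delta|x'|^2)$ belongs to $\PP$ over $B_2'$. Indeed, let $e$ be a unit vector and let $\omega$ be the length of the projection of $Dt$ to $e^\perp$. The trace of $D^2t$ on $Dt^\perp$ vanishes by minimality. Hence $|\tr_{e^\perp}D^2t|\le C|D^2\Gamma_j|\,\omega$, and
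\[
\Phi^{-1}\tr_{e^\perp}D^2\Phi\ge-o(1)\omega+2\delta(n-2)+\big((\omega-4\delta)^+\big)^2>0.
\]
The function $f_j+\Phi/20$ is at most $s=1+\kappa+e^{4\delta}/20$ on $\Gamma_j$ and at the chosen points. By Step 1 with $r=1$, it is less than $s+\kappa$ on $\{t=c_2\}$, where $c_2=c_2(n)>0$. On this graph
\[
f_j<1+2\kappa+(e^{4\delta}-e^{c_2})/20.
\]
Choosing $\delta$ and $\kappa$ small proves the claim.

\textit{Step 3. The function $\psi$.} Let $\psi(x')$ be the infimum of those $s$ for which, over some neighborhood of $x'$, there are graphs with $f_j<s$ for all large $j$. It is finite and upper semicontinuous, and $\psi\ge\phi$ a.e.

Let $h>\psi$ on $D$. Cover $D$ by finitely many balls, such that the double of each carries graphs at a constant level less than the minimum of $h$ on that double. Average these graphs with a partition of unity. By Lemma \ref{geo}(b), $f_j<h$ on the resulting graph for large $j$. This is the last assertion of the proposition.

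Next let $h$ be harmonic near a closed ball $D$, with $h>\psi$ on $\partial D$. Take a graph over $\partial D$ with $f_j<h$, and span it by a minimal graph. On the latter, $x_1=o(1)$, and $f_j-h+Ax_1^2$ is subharmonic by \eqref{Ah}. Thus $\psi\le h$ inside $D$, and $\psi$ is subharmonic.

Finally, suppose $\phi<\psi$ at a point $x'$ of approximate continuity of $\phi$. Apply Step 2 on a small ball about $x'$, with the levels $\phi(x')+\kappa$ and $\psi(x')+\kappa$ in place of $0$ and $1$. It gives $\psi(x')\le\psi(x')+\kappa-c\,(\psi-\phi)(x')$, which is false for small $\kappa$.
\end{proof}

\begin{lemma}\label{harm}
Let $f_j$ be admissible and thin over $\R^{n-1}$, with $\sigma_2(D^2f_j)\le1$ and $f_j(0)\le C$. Along a subsequence, $\phi_j$ epi-converges, and converges locally in measure, to a superharmonic function $q$. If $f_j$ is spanned, then $q$ is harmonic, and over every ball there are graphs with $f_j\le q+o(1)$.
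\end{lemma}

\begin{proof}
Over a fixed ball, choose $\delta_j\to0$ and $N_j\to\infty$ with $f_j\ge N_j$ for $\delta_j\le|x_1|\le1$. Put $A_j=\min\{N_j/2,1/\delta_j\}$ and $g_j=\min_{|x_1|\le1}(f_j-A_jx_1^2)$. After truncation at $N_j/2$, the functions $g_j$ and $\phi_j$ differ by at most $\delta_j$. If $P_j$ touches $g_j$ from below, then $D^2f_j\ge\operatorname{diag}(2A_j,D^2P_j)$ at some point. If the $P_j$ are bounded and $\Delta P_j\ge\kappa>0$, this matrix is eventually admissible with $\sigma_2>1$, which is impossible. Now apply Lemma \ref{abp} and Proposition \ref{min}.
\end{proof}

\section{Flat blow-up sets and a Harnack inequality along hypersurfaces}

\subsection{Flatness of the blow-up set}

\begin{proposition}\label{class}
Let $v_j$ be admissible solutions of $\sigma_2(D^2v_j)=c_j\le1$ on balls exhausting $\R^n$, where the $c_j$ are constants. Assume $v_j\ge-K(1+|x|^2)$ and $v_j(0)\le K$. Let $v$ be their epi-limit and $Z=\overline{\{v<\infty\}}$. Then $v_j$ is locally uniformly bounded in the interior of $Z$. If $n\le7$, or if $Z$ is convex, then after a rotation
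\[
Z=\{a\le x_1\le b\},\qquad -\infty\le a\le0\le b\le\infty.
\]
\end{proposition}

\begin{proof}
Put $E=\R^n\setminus Z$, $d=\operatorname{dist}(\cdot,Z)$, and $f_j=v_j/A_j$. If $A_j\to\infty$ slowly enough, $f_j$ epi-converges to $0$ on $Z$ and to $+\infty$ on $E$. Then
\[
I_j(y)=\min_x\left(f_j(x)+\tfrac12|x-y|^2\right)\longrightarrow\tfrac12d(y)^2
\]
locally uniformly. The minimum points satisfy $y=x+Df_j(x)$ and accumulate at points of $Z$ nearest to $y$. For compact $Y$, let $K_j(Y)$ be the set of minimum points for $y\in Y$.

\textit{Step 1. The supersolution property.} Let $\lambda$ be admissible with $\lambda_i>-1$. Since $\lambda_i\le\sigma_1$, for $0\le\theta\le1$ we have
\[
\sum_i\frac{\lambda_i}{1+\theta\lambda_i}\le\sigma_1-\frac{\theta|\lambda|^2}{1+\theta\sigma_1}=\frac{\sigma_1+2\theta\sigma_2}{1+\theta\sigma_1}.
\]
By Sard's theorem the minimum points are nondegenerate for a.e.\ $y$, and there $D^2I_j\le D^2f_j(I+D^2f_j)^{-1}$. Taking $\theta=1$ gives $\Delta I_j\le1$ a.e., and hence in distributions, by semiconcavity. In the limit $\Delta(d^2/2)\le1$, that is,
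\[
\nu:=-\Delta d\ \text{ is a nonnegative measure on }E.
\]
Integrating in $\theta$ instead gives
\begin{equation}\label{jac}
0\le\det(I+D^2f_j)\le(1+o(1))(1+\Delta f_j)\quad\text{on }K_j(Y).
\end{equation}

Take $Y=Z\cap\overline{B_R}$. On $K_j(Y)$, both $f_j$ and $Df_j$ tend to zero uniformly. Using \eqref{cal} with $\e_j\to0$, $\e_j\ge\sup_{K_j}|Df_j|$, we get $\int_{K_j}\Delta f_j\le C\e_j$. The area formula and \eqref{jac} give $|K_j|\ge|Y|-o(1)$. As $K_j$ accumulates on $Y$,
\begin{equation}\label{onZ}
f_j\to0\ \text{ and }\ Df_j\to0\quad\text{locally in measure on }Z.
\end{equation}
By Lemma \ref{geo}(a), $v_j\le A_j$ on each compact subset of the interior of $Z$ for large $j$. Since $A_j$ may diverge arbitrarily slowly, the first assertion follows.

If $Z$ is convex, $d$ is convex and superharmonic on $E$, hence locally affine. The components of $E$ are then half spaces, and we are done. From now on $n\le7$ and $E\neq\emptyset$.

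\textit{Step 2. One-sided minimality.} Let $\zeta\ge0$ be Lipschitz with compact support, and let $\pi$ be the nearest point projection to $Z$, defined a.e. For compact $Y\subset E$, the nearest points form a compact null set, because none of them is a density point of $Z$. So $|K_j(Y)|\to0$. By \eqref{jac}, \eqref{cal} and \eqref{onZ},
\[
\int_Y\zeta(\pi)\gamma_\e(d)\le\limsup_j\int\zeta\,\gamma_\e(|Df_j|)\Delta f_j\le\int_E|D\zeta|.
\]
In particular $|\{0<d<\tau\}\cap B_R|\le C_R\tau$ for $\tau\le1$.

Let $\zeta_0$ be another such function, equal to $\zeta$ on $Z$. With $h(t)=t/\sqrt{\e^2+t^2}$, so that $h'=\gamma_\e$, integration by parts gives
\[
\int_E\zeta_0h(d)\,d\nu=\int_E\zeta_0\gamma_\e(d)+\int_Eh(d)\,Dd\cdot D\zeta_0.
\]
(Use $h((d-\delta)^+)$ and let $\delta\to0$.) Now $\zeta_0\le\zeta(\pi)+Cd$, and $d\gamma_\e(d)\to0$ boundedly as $\e\to0$. Therefore
\begin{equation}\label{one}
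\int_E\zeta_0\,d\nu\le\int_E\left(|D\zeta|+Dd\cdot D\zeta_0\right).
\end{equation}
By mollification, \eqref{one} also holds when $\zeta-\zeta_0$ is a nonnegative $BV$ function with compact support in $E$.

Let $E_0$ be a component of $E$ and $\eta$ a cutoff. Take $\zeta=\zeta_0$ equal to $\eta$ on $E_0$ and to $\eta(1-d/\tau)^+$ elsewhere. Letting $\tau\to0$ gives $\int_{E_0}\eta\,d\nu\le2\int_{E_0}|D\eta|$. Hence $E_0$ is unbounded, since otherwise $d$ would be harmonic on it. Nor is $E_0$ a slab, since for a standard cutoff of $B_R$ the two sides would be of orders $R^{n-1}$ and $R^{n-2}$.

\textit{Step 3. Stable minimal hypersurfaces.} Fix $R$ and write $E_s=\{d>s\}$. Let $d_\delta$ be a mollification of $d$ and $V=Dd_\delta$. Then $|V|\le1$, and $\dv V\le0$ on $E_\delta$. We use only generic $s$. For these, $E_s$ has locally finite perimeter, $\{d=s\}$ is its reduced boundary up to an $\HH$-null set, and $V$ tends $\HH$-a.e.\ to its inner normal along a sequence $\delta\to0$.

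Let $F=E_s\setminus D$ minimize perimeter among all choices of $D\subset E_s\cap\overline{B_R}$. The divergence theorem for $V$ on $F'\setminus E_s$ shows that replacing a competitor $F'\subset E_{s/2}$ by $F'\cap E_s$ does not increase perimeter. So $F$ also minimizes among subsets of $E_{s/2}$ that agree with it outside $\overline{B_R}$. It is therefore locally perimeter minimizing in $B_R$. As $n\le7$, $\partial F\cap B_R$ is a smooth embedded minimal hypersurface \cite{G}, and it is stable. Comparison with $E_s\setminus\overline{B_R}$ bounds the perimeter of $F$ in $\overline{B_R}$ by $C(n)R^{n-1}$. The Schoen--Simon estimate \cite{SS}, for embedded stable minimal hypersurfaces of dimension at most six with such an area bound, gives
\begin{equation}\label{curv}
|II_{\partial F}|\le C(n)/R\quad\text{in }B_{R/2}.
\end{equation}

\textit{Step 4. They approach $Z$.} Let $\Sigma=\partial^*D\cap E_s$ and $S=\partial^*D\setminus E_s$, and let $N$ be the outer normal of $D$. We claim that
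\begin{equation}\label{near}
\HH(\Sigma\cap E_\kappa)\to0\quad\text{as }s\to0,\text{ for every }\kappa>0.
\end{equation}
In this step constants may depend on $R$, and $o(1)$ refers to $\delta\to0$.

Fix a cutoff $\eta$ equal to $1$ on $B_{2R}$. For small $\tau\ge4s$, put $\zeta_0=\min\{1,(2\eta-d/\tau)^+\}$. The integrand $|D\zeta_0|+Dd\cdot D\zeta_0$ is at most $C\tau$ on $E$, and its support there has measure at most $C\tau$. So \eqref{one}, with $\zeta=\zeta_0+(1-\zeta_0)1_D$, gives
\[
\int_E\zeta_0\,d\nu+\int_D|D\zeta_0|\le\int_\Sigma(1-\zeta_0)+C\tau^2.
\]
Minimality of $F$ and the divergence theorem for $\zeta_0V$ on $D$ give
\[
\HH(\Sigma)\le\HH(S)\le\int_\Sigma\zeta_0V\cdot N+\int_D|D\zeta_0|+\int_E\zeta_0\,d\nu+o(1).
\]
Since $|\nabla_\Sigma d_\delta|^2\le2(1-V\cdot N)$, these two inequalities yield
\[
\int_\Sigma\zeta_0|\nabla_\Sigma d_\delta|^2\le C\tau^2+o(1).
\]

Let $\chi$ increase smoothly from $0$ to $1$ on $[\tau/2,\tau]$. The forward flow of $-\chi(d_\delta)x$ preserves $E_s$ and maps $\overline{B_R}$ into itself, so it produces competitors for $F$. The first variation gives
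\[
(n-1)\int_\Sigma\chi(d_\delta)\le R\int_\Sigma\chi'(d_\delta)|\nabla_\Sigma d_\delta|.
\]
By Cauchy--Schwarz,
\[
\HH(\Sigma\cap E_{2\tau})\le C\,\HH\big(\Sigma\cap\{\tau/4<d<2\tau\}\big)^{1/2}.
\]
The area of $\Sigma$ is bounded, and the number of dyadic $\tau\in[4s,\kappa/2]$ tends to infinity as $s\to0$. Choosing the best such $\tau$ proves \eqref{near}.

\textit{Step 5. Conclusion.} The components of $E$ are unbounded and $D\subset\overline{B_R}$. So \eqref{near} implies $1_D\to0$ in $L^1_{\rm loc}(E)$. Let $R\to\infty$, with $s\to0$ fast enough. By \eqref{curv} and \eqref{near}, the sets $F$ exhaust $E$, and their boundaries accumulate only on $Z$, with curvature tending to zero.

Let $y\in E$, and let $z\in Z$ be a nearest point. The boundaries cross the segment $[y,z]$ near $z$, so in the limit they give a hyperplane through $z$ contained in $Z$. It is orthogonal to $y-z$. Any two such hyperplanes are parallel, because the approximating hypersurfaces are embedded. Hence $d$ depends on one variable. Since $E$ has no slab components, $Z$ has the stated form.
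\end{proof}

\subsection{Harnack inequality along hypersurfaces}
Given $\theta$, $\Lambda$ and a positive function $v$, call a point $x$ \emph{$r$-good} if, in some Euclidean coordinates centered at $x$, there is a graph over $\overline{B_r'}$ of height at most $\theta r$ on which $v\le\Lambda v(x)$.

\begin{proposition}\label{harn}
Let $n\le7$. For every small $\theta>0$ there is $\Lambda\ge2$ such that the origin is $1$-good for every admissible solution $v\ge1$ of \eqref{eq} in $B_{4\Lambda}$.
\end{proposition}

\begin{proof}
We claim that, for suitable $\Lambda$, a point $x$ is $r$-good whenever $r\le1$ and all points of $B_{\Lambda r}(x)$ are $r/2$-good. This suffices. By continuity, all points of $B_{3\Lambda}$ are $r$-good for some small dyadic $r$, and doubling $r$ up to $1$ costs at most $2\Lambda$ in radius.

Suppose that for some $\theta$ the claim fails for every $\Lambda=j$. Normalize $x=0$, $r=1$ and $v(0)=1$. We obtain positive admissible solutions $v_j$ of $\sigma_2=c_j\le1$ on $B_{j+1}$. Apply Proposition \ref{class}. If $Z$ had interior, $v_j$ would be bounded on a flat unit disc at height at most $\theta$, and the origin would be good. So $Z=\{x_1=0\}$, and $v_j$ is thin.

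By Lemma \ref{harm}, $\min_{x_1}v_j$ tends to a superharmonic $q\ge0$ with $q(0)\le1$. Every ball of radius $1/100$ in $B_3'$ contains a point with $q\le C(n)$. We thus find finitely many sequences $z_j$ with $v_j(z_j)\le C(n)$, whose limits are $1/20$-dense in $\{0\}\times B_2'$. These points are $1/2$-good. So each is the center of a disc of radius $1/2$ carrying a graph with $v_j\le C(n)j$.

Apply Proposition \ref{class} to $v_j/j$, obtaining a set $Z'\supset Z$. If $Z$ lay in the interior of $Z'$, the gradient estimate would give $v_j/j\to0$ locally uniformly on $Z$, and again the origin would be good. So we may assume $Z'\subset\{x_1\le0\}$. The graphs just found accumulate in $Z'$, so their discs are tilted by at most $2\theta$. By minimal replacement, we get graphs over $B'_{1/8}(z_j')$ on which $|x_1|\le C(n)\theta$ and $v_j\le C(n)j$. Hence
\[
f=v_j/j+x_1^2/\theta^2\in\PP
\]
is at most $C(n)$ on these graphs, while $\min_{x_1}f\to0$ in measure as $j\to\infty$.

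If this happened for a sequence $\theta\to0$, a diagonal choice of $j$ would give a thin spanned sequence $f$ over $B_2'$ with $\phi=0$. Proposition \ref{min} would then give a graph over $\overline{B_1'}$ with $f<1$. On it $v_j<j$ and $|x_1|<\theta$, so the origin would be good, a contradiction.
\end{proof}

\section{Improvement of flatness and rigidity}

Let $u$ be an admissible entire solution satisfying \eqref{low}. Move the origin to a minimum point of $u+2K|x|^2$ and subtract an affine function. With a new $K$, conditions \eqref{low} and \eqref{seg} are preserved, and
\begin{equation}\label{norm}
u(0)=0,\qquad u\ge-K|x|^2.
\end{equation}
Say that $u$ is \emph{$\e$-flat at scale $r$} if, after a rotation, there are a harmonic polynomial $q(x')$ of degree at most two and a graph $\Gamma$ over $\overline{B_r'}$, of height at most $r$, such that
\begin{equation}\label{fl}
u\ge q+r|x_1|-\e r^2\ \text{ in }B_{2r},\qquad u\le q+\e r^2\ \text{ on }\Gamma.
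\end{equation}
Let $\e(r)$ be the infimum of such $\e$.

\begin{proposition}\label{flat}
In every dimension, $\liminf_{k\to\infty}\e(2^k)>0$.
\end{proposition}

\begin{proof}
For small $\e$, conditions \eqref{norm} and \eqref{fl} give $|x_1|\le2\e r$ on $\Gamma$, then $|q(0)|\le C\e r^2$, and $q\ge-Cr^2$ on $B_r'$. Since $q$ is harmonic, $|q|\le Cr^2$ there. Also $\e(r)\le4\e(2r)$ when $\e(2r)$ is small. Finally $\e(1)>0$, since \eqref{fl} with $r=1$ gives $u(s,0)\ge s-C\e$, whereas $u(s,0)=O(s^2)$.

\textit{Step 1. Choice of scales.} Suppose the proposition fails. Choose $k_j$ with $\e(2^{k_j})<4^{-j}/j$, and let $k<k_j$ be the largest index with $\e(2^k)\ge1/j$. Then $k_j-k\ge j$. Put $\e=5/j$ and $u_j(x)=4^{-k}u(2^kx)$. This function is $\e$-flat at the scales $1,2,\dots,2^j$, and is not $\e/6$-flat at scale $1$.

Let $(e,q)$ and $(\tilde e,\tilde q)$ be the normals and polynomials at scales $r$ and $2r$. Let $\theta$ be the sine of the angle between $e$ and $\tilde e$, and let $h=(q-\tilde q)|_{e^\perp}$. Comparing the two bounds on the graph at scale $r$ gives
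\[
h\ge2r|x\cdot\tilde e|-C\e r^2\ \text{ on }B_r',\qquad h(0)\le C\e r^2,\qquad|\Delta h|\le C\theta^2.
\]
Averaging over $B'_{\kappa r}$, with $\kappa$ small and fixed, gives $\theta\le C\e$. It follows that $|q-\tilde q|\le C\e r^2$ on $B_r$.

Use the coordinates and the polynomial $q_j$ of scale $1$, and write
\[
u_j(x)=q_j(x')+\e U_j(t,x'),\qquad x_1=\e t.
\]
Sum the above estimates over scales, and use minimal replacement with \eqref{Ah}. For each dyadic $\lambda$ and large $j$ we obtain
\begin{equation}\label{U}
U_j\ge\lambda|t|-C\lambda^{5/2}\ \text{ for }x\in B_{2\lambda},\qquad U_j\le C\lambda^{5/2}\ \text{ on a graph over }B'_{\lambda/4}.
\end{equation}
The equation becomes
\begin{equation}\label{don}
\mathcal D[U_j]=1-\sigma_2(D^2q_j+\e D'^2U_j),\qquad\mathcal D[U]:=U_{tt}\Delta'U-|D'U_t|^2.
\end{equation}
We may assume $1-\sigma_2(D^2q_j)\to c\ge1$. Define
\[
W_j(p,x')=\max_{|x_1|\le2}(pt-U_j),\qquad L=c\,\partial_{pp}+\Delta'.
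\]
By \eqref{U}, $|W_j|\le C\lambda^{5/2}$ for $|p|,|x'|\le\lambda/4$. Near-maximizers have locally bounded $t$, so $W_j$ is convex and locally uniformly Lipschitz in $p$. If a quadratic $P(p,x')$ has $P_{pp}>0$, its Legendre transform $P^*$ in $p$ satisfies
\begin{equation}\label{leg}
\mathcal D[P^*]=-\Delta'P/P_{pp}.
\end{equation}

\textit{Step 2. The limit is a continuous subsolution.} Suppose bounded quadratics $P$ touch $W_j$ from above, with $LP\le-\kappa<0$. After a small perturbation, $P_{pp}$ is bounded below by a positive constant. Then $P^*$ touches $U_j$ from below, and $\mathcal D[P^*]\ge c+\kappa'$ with $\kappa'>0$. For large $j$, the function $q_j+\e P^*(x_1/\e,x')$ is admissible with $\sigma_2>1$, which is impossible. Lemma \ref{abp}, applied to $-W_j$ after scaling $p$, shows that $W_j\to W$ in $L^1_{\rm loc}$, where $-W$ is the epi-limit and $LW\ge0$. By the Lipschitz bound, the convergence holds on every slice $p=\text{const}$.

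For fixed $p$ and large fixed $A$, the functions
\begin{equation}\label{fp}
f_j^p=U_j-pt+Ax_1^2/\e
\end{equation}
belong to $\PP$ as functions of $x$, by \eqref{Ah}. They are thin and spanned by \eqref{U}, and their last term tends to zero where $t$ is bounded. By Proposition \ref{min}, $\Delta'W\le0$ on every slice.

The mollification $W^\delta$ in $p$ thus satisfies $-C_\delta\le\Delta'W^\delta\le0$ and $|W^\delta-W|\le C\delta$ locally. So $W$ agrees a.e.\ with a continuous function. Being $L$-subharmonic, it is continuous. Proposition \ref{min} now gives, for each $p$ and over each ball, graphs $\Gamma^p_j$ on which
\begin{equation}\label{Gp}
U_j\le pt-W(p,x')+o(1).
\end{equation}
In particular, $W_j\to W$ locally uniformly.

\textit{Step 3. The limit is a solution.} Fix $p_-<p_0<p_+$ and put $W^*(t,x')=\max_{p_-\le p\le p_+}(pt-W)$. We claim that $U_j\to W^*$ locally uniformly in the open set
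\begin{equation}\label{set}
\frac{W(p_0,x')-W(p_-,x')}{p_0-p_-}<t<\frac{W(p_+,x')-W(p_0,x')}{p_+-p_0}.
\end{equation}
The lower bound is immediate. By \eqref{Gp} and $p_0t-U_j\le W(p_0,x')+o(1)$, compact subsets of \eqref{set} eventually lie between $\Gamma_j^{p_-}$ and $\Gamma_j^{p_+}$. Divide $[p_-,p_+]$ into intervals of length at most $\delta$. A point of such a compact set lies between the graphs of two consecutive division points $p,\tilde p$. On both graphs $f_j^p\le-W(p,x')+C\delta$. Lemma \ref{geo}(b), on a ball where $W(p,\cdot)$ oscillates by less than $\delta$, gives $U_j\le W^*+C\delta$ at the point. This proves the claim.

Now let a quadratic $P$ touch $W$ from below at $(p_0,x_0')$. If $P_{pp}\le0$, then $LP\le0$, because $\Delta'W\le0$. If $P_{pp}>0$, take $p_\pm$ close to $p_0$, and put $t_0=P_p(p_0,x_0')$. The point $(t_0,x_0')$ lies in \eqref{set}, and $P^*$ touches $W^*$ from above there. Passing to the limit in \eqref{don} gives $\mathcal D[P^*]\ge c$. So $LP\le0$ by \eqref{leg}.

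Therefore $LW=0$. Its growth is of order at most $5/2$, so $W$ is a polynomial of degree at most two.

\textit{Step 4. The case $W_{pp}=0$.} Here $W=p\,\ell(x')+Q(x')$, with $\ell$ affine and $Q$ harmonic. By \eqref{norm},
\[
W_j(0,0)\le-U_j(0,0)+o(1)\le W_j(p,0)+o(1)
\]
for every $p$. Hence $\ell(0)=0$. Taking $p=\pm2$ gives
\[
u_j\ge q_j-\e Q+2|x_1-\e\ell(x')|-o(\e)\quad\text{in }B_2.
\]
By \eqref{Gp} with $p=0$, we also have $u_j\le q_j-\e Q+o(\e)$ on a graph over $\overline{B_4'}$, which we may take minimal by \eqref{Ah}. Rotate so that $\{x_1=\e\ell\}$ becomes horizontal. This moves $x'$ by $O(\e|x_1-\e\ell|+\e^2)$. So $u_j$ is $o(\e)$-flat at scale $1$, contrary to Step 1.

\textit{Step 5. The case $W_{pp}>0$.} By Step 3, $U_j$ converges locally uniformly to the quadratic Legendre transform $W^*$, and $\mathcal D[W^*]=c$. We use Savin's theorem \cite[Theorem 1.1]{Sa} in the following form. Let $F$ be monotone on symmetric matrices, and $C^2$ and uniformly elliptic near a zero $M_0$. If a solution of $F(D^2U)=0$ in $B_1$ is close enough in $L^\infty$ to a quadratic with Hessian $M_0$, then $D^2U(0)$ is as close to $M_0$ as we wish. The closeness required depends only on the desired accuracy and on the bounds for $F$ near $M_0$.

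Let $\mathcal A_j$ be the set of matrices $D^2U$ for which $q_j+\e U(x_1/\e,x')$ is admissible with $\sigma_2\ge1$. Put $F_j(M)=\sup\{s:M-sI\in\mathcal A_j\}$. Then $F_j$ is monotone and $F_j(D^2U_j)=0$. Near $D^2W^*$, the boundary of $\mathcal A_j$ is given by \eqref{don}, and $\mathcal D$ is strictly elliptic there because $W^*_{tt}>0$ and $c>0$. So the $F_j$ are uniformly smooth and uniformly elliptic near $D^2W^*$, and have zeros tending to it. Savin's theorem gives $\partial_{tt}U_j(0)\to W^*_{tt}>0$. Hence
\[
|D^2u(0)|\ge\partial_{tt}U_j(0)/\e\to\infty,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{eq}, $\Delta u$ never vanishes. Suppose $\Delta u<0$. The rescalings $w=-R^{-2}u(Rx)$ are admissible, and they are bounded in $L^1_{\rm loc}$ by \eqref{low} and the mean value inequality. The gradient estimate near a maximum point of $(3-|x|)^n|w|$ in $B_3$ gives $\sup_{B_2}|w|\le C\int_{B_3}|w|$. So \eqref{LW} applies.

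Now let $u$ be admissible and satisfy \eqref{norm}. Apply Proposition \ref{class} to $u_j=R_j^{-2}u(R_jx)$, with dyadic $R_j\to\infty$. Under \eqref{seg} the set $Z$ is convex, so in both cases of the theorem $Z=\{a\le x_1\le b\}$. If $Z=\R^n$, we conclude by \eqref{LW}.

Otherwise we may assume $b<\infty$. Multiply $R_j$ by slowly diverging powers of $2$, so that $u_j\to\infty$ locally uniformly in $\{x_1>0\}$. Applying Proposition \ref{class} again, we have $Z=\{a\le x_1\le0\}$. We derive a contradiction.

\textit{Step 1. A thin spanned sequence.} Put $f_j=u_j-p_jx_1$, where $p_j=0$ if $a=0$, and $p_j\to\infty$ slowly if $a<0$. If the divergence is slow enough, then on every ball $f_j\ge-K|x|^2-o(1)$ and $f_j\to\infty$ locally uniformly off $\{x_1=0\}$. Moreover $p_jx_1\le o(1)$ wherever $f_j$ stays bounded.

The sequence $f_j$ is spanned. If $n\le7$, apply Proposition \ref{harn} to $\rho^{-2}f_j(\rho x)+C_\rho$. By thinness the resulting disc is tilted by at most $2\theta$, and minimal replacement gives graphs over $B'_{\rho/4}$ with $f_j$ bounded. Under \eqref{seg}, Lemma \ref{harm} provides $n$ sequences of points with $f_j$ bounded, converging to the vertices of an arbitrarily large simplex in $\{x_1=0\}$. Both $u_j$ and $-p_jx_1$ are bounded above at these points. By \eqref{seg} and linearity, both are bounded above on the simplex that the points span.

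Lemma \ref{harm} now gives a harmonic limit $q\ge-K|x'|^2$ with $q(0)=0$. So $q$ is a quadratic form. Over $B_4'$ there are graphs $\Gamma_j\to0$ with $u_j\le q+o(1)$.

\textit{Step 2. The case $a=0$.} By thinness and epi-convergence, $u_j\ge q+|x_1|-o(1)$ in $B_2$. Hence $\e(R_j)\to0$, contrary to Proposition \ref{flat}.

\textit{Step 3. The case $a<0$.} In $\{a<x_1<0\}$, the $u_j$ converge smoothly to a solution $v\ge-K|x|^2$. Fix a small $\delta<|a|$. By Lemma \ref{geo}(b), $u_j\le C$ between $\{x_1=-\delta\}$ and $\Gamma_j$ over $\overline{B_2'}$. Compare the subharmonic function $u_j-q$ with the harmonic function on $(-\delta,\delta_j)\times B_2'$ that is $0$ on the top face and a large constant on the other faces, where $\max\Gamma_j<\delta_j\to0$. We obtain
\[
g(s,x'):=v(-s,x')-q(x')\le Cs\qquad\text{for }0<s<\delta,\ |x'|\le1.
\]
Each $g(s,\cdot)$ is subharmonic, and $g(s,0)\ge-Ks^2$. So $\int_{B_1'}|g|\,dx'\le Cs$.

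Let $\eta\ge0$ be a radial bump function in $B_1'$ with integral $1$, and set $m(s)=\int\eta g\,dx'$. Then
\[
-Ks^2\le m(s)\le Cs,\qquad\int\eta\,\Delta'v\,dx'=\int g\,\Delta'\eta\,dx'\le Cs.
\]
The equation gives $2\le(\Delta v)^2-v_{11}^2\le2\Delta v\,\Delta'v$. By Cauchy--Schwarz, $\int\eta\,\Delta v\,dx'\ge1/(Cs)$. Thus $m''\ge1/(Cs)-Cs$, and $m(s)/s\to-\infty$ as $s\to0$. This contradicts $m\ge-Ks^2$.
\end{proof}

\section{A positive nonquadratic solution in dimension eight}

\begin{proof}[Proof of Theorem \ref{ex}]
Adding dummy variables, it suffices to take $n=8$. Let $J=\operatorname{diag}(I_4,-I_4)$ and
\[
\xi=Jx\cdot x,\qquad\rho=|x|^2,\qquad z=\xi/\rho,\qquad\omega=x/|x|,\qquad v=J\omega.
\]
The Simons cone is $\{\xi=0\}$, and $v\cdot\omega=z$. Off the cone, the function $h=|\xi|^\beta\rho^\alpha$ has $D^2h=2hM/\rho$, where
\[
M=\alpha I+\frac\beta zJ+\frac{2\beta(\beta-1)}{z^2}v\otimes v+\frac{2\alpha\beta}z(v\otimes\omega+\omega\otimes v)+2\alpha(\alpha-1)\omega\otimes\omega.
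\]
Direct computation gives $\tr M=2\beta(\beta-1)z^{-2}+2\alpha(\alpha+2\beta+3)$ and
\begin{equation}\label{s2}
\sigma_2(M)=\frac{2\beta}{z^2}\big[(\beta-\alpha)(2\alpha-\beta)-\beta-5\alpha\big]+2\alpha\big[7\alpha^2+15\alpha\beta+2\beta^2+7\alpha-\beta\big].
\end{equation}
When $\alpha+\beta=64$, the first term is $-4\beta(\beta-38)(3\beta-112)z^{-2}$. Therefore the polynomial
\[
U=\xi^{38}\rho^{26}\quad\text{satisfies}\quad\sigma_2(D^2U)=c_1U^2/\rho^2,\qquad c_1>0.
\]
Write $\langle A,B\rangle=\tr A\tr B-\tr AB$, so that $\sigma_2(A+B)=\sigma_2(A)+\langle A,B\rangle+\sigma_2(B)$. The pairings of $v\otimes v$ with $v\otimes v$, $v\otimes\omega+\omega\otimes v$ and $J$ are $0$, $0$ and $-z$. Hence any two matrices of the form $M$ have pairing $O(z^{-2})$.

\textit{Step 1. A subsolution.} Put
\[
P=\xi^2\rho,\qquad k=(1+\rho)^{-1/5},\qquad V=U+\e P,\qquad H=V/(\rho z^2),\qquad\underline u=V-k,
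\]
with $0<\e<1$. The eigenvalues of $-D^2k$ are $\frac{2k}{5(1+\rho)}(1,\dots,1,\mu)$, where the radial one has $-7/5<\mu\le1$. So $-k$ is admissible, and
\[
D^2k-(\Delta k)I=aI+a'\omega\otimes\omega,\qquad a\ge\frac k{1+\rho},\quad a'\ge0.
\]
We have $\Delta V\ge H$, and $V_{\omega\omega}\ge0$ by the homogeneity of $U$ and $P$. Consequently
\[
\sigma_2(D^2\underline u)\ge\sigma_2(-D^2k)+\frac{kH}{1+\rho}+\frac{c_1U^2}{\rho^2}-C\e\frac{PH}\rho.
\]
For $\rho\le1$ we have $P/\rho\le1$. For $\rho\ge1$ we have
\[
P=(z^2U)^{1/20}\rho^{-1/5}\le z^2U+2k.
\]
This gives $V\le2U+2k$, and then $PH/\rho\le2U^2/\rho^2+4kH/\rho$. Fix $\e$ small. Since $H\ge\e\rho^2$, we get
\[
\sigma_2(D^2\underline u)\ge\sigma_2(-D^2k)+\tfrac\e2\rho^2(1+\rho)^{-6/5}\ge c_0>0.
\]
By continuity this holds on all of $\R^8$. Also $\Delta\underline u>0$, and $U-1\le\underline u\le2U+2$.

\textit{Step 2. A supersolution.} For $0<\delta<1<N$, put
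\[
\overline U=\xi^{38}\left(\rho^\delta+N|\xi|^\delta\right)^{26/\delta},\qquad\vartheta=\frac{N|z|^\delta}{1+N|z|^\delta}.
\]
Then $U\le\overline U\le C(\delta,N)U$, and $\overline U$ is $C^2$ with vanishing Hessian on the cone. Off the cone,
\[
D^2\overline U=\frac{2\overline U}\rho\overline M,\qquad\overline M=M+\frac{52\,\delta\,\vartheta(1-\vartheta)}{z^2}\,w\otimes w,\qquad w=v-z\omega,
\]
where $M$ is taken with $\beta=38+26\vartheta$ and $\alpha=26(1-\vartheta)$. The pairings of $w\otimes w$ with $v\otimes v$, $v\otimes\omega+\omega\otimes v$ and $J$ are $1-z^2$ times $z^2$, $2z$ and $z$. So $\langle M,w\otimes w\rangle$ is bounded. By \eqref{s2}, with an absolute constant $C$,
\[
z^2\sigma_2(\overline M)\le-\vartheta+Cz^2(1-\vartheta)+C\delta\vartheta\le(-1+C/N+C\delta)\vartheta.
\]
For small $\delta$ and large $N$, we conclude that $\sigma_2(D^2\overline U)\le0$ on $\R^8$.

\textit{Step 3. The solution.} By Caffarelli--Nirenberg--Spruck \cite[Theorem 3]{CNS}, the equation $\sigma_2(D^2u_R)=c_0$ has a smooth admissible solution in $B_R$ with boundary values $\underline u$. The comparison principle gives $u_R\ge\underline u$. At an interior maximum of $u_R-2\overline U$ we would have $\sigma_2(2D^2\overline U)\ge c_0$, contrary to Step 2. Hence
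\[
U-1\le u_R\le2\overline U+2\quad\text{in }B_R.
\]
By the interior estimates, a subsequence converges smoothly to an entire solution $u_\infty$ with the same bounds. The function $c_0^{-1/2}(u_\infty+2)$ is a positive solution of \eqref{eq}, comparable to $1+\xi^{38}\rho^{26}$. In particular, it is not quadratic.
\end{proof}

\end{document}
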